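\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cc}{\mathfrak{c}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A converse to Calkin's theorem]{Locally Dominated Operators and a Converse to Calkin's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Mathematics Subject Classification: 46B07, 46B09, 46C15, 47L10, 47L20\\\indent Keywords: Banach spaces, closed operator ideals, type and cotype}

\begin{abstract}
We count the closed ideals of operators on the $\ell_p$-sum of a general Banach space. If $X$ is separable and has the approximation property, then $\cL(\ell_2(X))$ has exactly $2^{\cc}$ closed ideals unless $X$ is isomorphic to a Hilbert space. If $X$ is a separable non-Hilbertian space which has nontrivial type or is a Banach lattice, then $\cL(\ell_p(X))$ has exactly $2^{\cc}$ closed ideals for every $1<p<\infty$, with at most one exception. The method also extends the theorem of Johnson and Schechtman on $L_p$ to a large class of rearrangement invariant spaces.
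\end{abstract}

\maketitle

\section{Introduction}

Fix a nonzero Banach space $X$ and a number $1<p<\infty$, and let $\ell_p(X)$ denote the space of $p$-summable sequences in $X$. Many of the classical reflexive spaces have this form, and the closed ideals of the operator algebra $\cL(\ell_p(X))$ have been counted for some special choices of $X$.
\begin{itemize}
\item If $X$ is the scalar field then there are exactly three. This is due to Calkin \cite{Ca41} for $p=2$, and to Gohberg, Markus and Feldman \cite{GMF67} in general.
\item If $X=L_p$ and $p\neq2$ then there are exactly $2^{\cc}$, by a theorem of Johnson and Schechtman \cite{JS21}.
\item If $X=\ell_q$ with $1<q<\infty$ and $q\neq p$ then there are exactly $2^{\cc}$, by the theorem of Freeman, Schlumprecht and Zs\'ak \cite{FSZ21} on $\ell_p\oplus\ell_q$.
\end{itemize}
\noindent(Here $\cc$ is the cardinality of the continuum. A separable space carries only $\cc$ operators, so $2^{\cc}$ is the largest possible number.) The proofs depend on the fine structure of the spaces involved. Nevertheless one may conjecture a general dichotomy: if $X$ is separable and has the approximation property, then either $\ell_p(X)$ is isomorphic to $\ell_p$ or $\cL(\ell_p(X))$ has $2^{\cc}$ closed ideals.

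In this paper we prove the conjecture for $p=2$ (Theorem \ref{hilbert}). Thus, among the separable spaces with the approximation property which are isomorphic to their own $\ell_2$-sums, Hilbert space is the only one with fewer than $2^{\cc}$ closed ideals.

For the other exponents, let $X$ be a separable non-Hilbertian space which has nontrivial type or is a Banach lattice. We show that $\cL(\ell_p(X))$ has $2^{\cc}$ closed ideals unless $p\neq2$ and $X$ has the same type and cotype indices as $\ell_p$ (Theorem \ref{main}). This leaves at most one exceptional exponent for each $X$, and the example $X=\ell_p$ shows that one exception must be allowed. We do not settle the conjecture at the exceptional exponent.

Our notation follows \cite{DJT95} and \cite{LT79}. Scalars are real; in the complex case one splits coefficient sequences into real and imaginary parts, and only the constants change. Ideals are two-sided, and $\{0\}$ and the whole algebra are counted among them. A space is {\bf Hilbertian} if it is isomorphic to a Hilbert space. We write $L_p=L_p[0,1]$, and $p'$ is the exponent conjugate to $p$. The symbol $\norm{\cdot}_s$ denotes the $\ell_s$-norm of a scalar sequence or the $L_s$-norm of a random vector, and $(r_j)$ is a Rademacher sequence. We let $p_X$ be the supremum of the types of $X$ and $q_X$ the infimum of its cotypes, and we say that $X$ has {\bf nontrivial type} if $p_X>1$. The relation $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on the spaces and exponents under discussion.

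By a {\bf dual pair} we mean a pair $(E,F)$ of nonzero Banach spaces such that $F=E^*$ or $E=F^*$. If $\Omega$ is a finite probability space, then $(L_p(\Omega;E),L_{p'}(\Omega;F))$ is again a dual pair.

We shall use the following known results on type and cotype. Most of them can also be found in \cite[Chapters 11--14]{DJT95}.

\begin{proposition}\label{facts}Let $(E,F)$ be a dual pair.
\begin{enumerate}
\item\label{Kconvex}{\rm(\cite{Ps82})} Suppose $E$ has nontrivial type. Then so does $F$, and both have finite cotype. Moreover $\norm{\sum_{j\leq n}r_j\E(r_jf)}_2\lesssim\norm{f}_2$ for all $n$ and all $f\in L_2(E)$. For $2\leq r<\infty$, $E$ has cotype $r$ if and only if $F$ has type $r'$.
\item\label{kwapien}{\rm(\cite{Kw72})} If $E$ has type $2$ and cotype $2$, then it is Hilbertian.
\item\label{pisier}{\rm(\cite[Chapter 4]{Ps86})} If $E$ has the approximation property and both $E$ and $E^*$ have cotype $2$, then $E$ is Hilbertian.
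\item\label{MP}{\rm(\cite{MP76})} If $E$ has no finite cotype, then it contains $2$-isomorphic copies of all the spaces $\ell_\infty^m$. Gaussian and Rademacher variables define the same notion of cotype.
\item\label{summing}{\rm(\cite[Theorems 2.12, 11.12 and 11.14]{DJT95})} If $q_E<r<\infty$, then for every operator $u:\ell_\infty^n\to L_2(E)$ there is a probability vector $(\mu_j)$ such that $\norm{uc}\lesssim\norm{u}(\sum\mu_j|c_j|^r)^{1/r}$ for all $c$.
\item\label{lattice}{\rm(\cite[\S1.f]{LT79})} If $E$ is a Banach lattice and both $E$ and $E^*$ have finite cotype, then $E$ has nontrivial type.
\end{enumerate}
\end{proposition}

The Khintchine--Kahane inequalities and the contraction principle will be used without comment. We also need two further moment inequalities.

\begin{proposition}\label{moments}Let $(\zeta_i)$ be a finite sequence of independent, symmetric, bounded random vectors in a Banach space.
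\begin{enumerate}
\item\label{HJ}{\rm(Hoffmann-J{\o}rgensen; \cite[Theorem 6.20]{LeT91})} For $1\leq s<\infty$,
\[\norm{\sum\zeta_i}_s\leq C_s\left(\norm{\sum\zeta_i}_2+\max_i\norm{\zeta_i}_\infty\right).\]
\item\label{rosenthal}{\rm(Rosenthal \cite{Ro70})} If the $\zeta_i$ are scalar and $2\leq s<\infty$, then
\[\norm{\sum\zeta_i}_s\leq C_s\left(\Big(\sum\norm{\zeta_i}_2^2\Big)^{1/2}+\Big(\sum\norm{\zeta_i}_s^s\Big)^{1/s}\right).\]
\end{enumerate}
\end{proposition}

The paper has three more sections. In the next one we measure how well an operator is dominated, on $N$ vectors at a time, by operators into $L_p$. This reduces the construction of $2^{\cc}$ ideals to a problem about finite-rank operators. In Section 3 we solve that problem by random sampling and prove the main theorems. In Section 4 we apply the method to rearrangement invariant spaces, where no $\ell_p$-sum is assumed.

\section{The constants $\lambda_{p,N}$}

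\begin{definition}Let $X$ and $Y$ be Banach spaces, $T\in\cL(X,Y)$, $1<p<\infty$ and $N\in\N$. We define $\lambda_{p,N}(T)$ as the infimum of those $C$ such that for any $x_1,\dots,x_N\in X$ there is $V\in\cL(X,L_p)$ with $\norm{V}\leq C$ and
\[\norm{Tx_k}\leq\norm{Vx_k},\qquad k=1,\dots,N.\]
When $p$ is understood we write $\lambda_N(T)$.\end{definition}

\begin{proposition}\label{properties}These constants have the following properties.
\begin{enumerate}
\item\label{ideal}$\norm{T}\leq\lambda_N(T)\leq\lambda_{N+1}(T)$, and $\lambda_N(BTA)\leq\norm{B}\lambda_N(T)\norm{A}$.
\item\label{dominated}Suppose that for any $x_1,\dots,x_N\in X$ there is an operator $W$ from $X$ into $\ell_2$ or $\ell_p$ such that $\norm{W}\leq C$ and $\norm{Tx_k}\leq\norm{Wx_k}+\epsilon\norm{x_k}$ for all $k$. Then $\lambda_N(T)\leq2(C+N\epsilon)$. In particular, $\lambda_N(T)$ is always finite.
\item\label{finite-rank}If $T$ has finite rank then $\sup_N\lambda_N(T)<\infty$.
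\item\label{sums}If $T=\bigoplus T_m$ is a diagonal operator on an $\ell_p$-sum, then $\lambda_N(T)\leq\sup_m\lambda_N(T_m)$.
\end{enumerate}\end{proposition}

\begin{proof}Part \eqref{ideal} is immediate. For the rest, recall that $\ell_2$ and $\ell_p(L_p)$ embed isometrically into $L_p$. In \eqref{dominated}, choose norm-one functionals with $x_k^*(x_k)=\norm{x_k}$ and take
\[Vx=2Wx\oplus2\epsilon\,(x_k^*(x))_{k=1}^N\in L_p\oplus_p\ell_p^N.\]
In \eqref{finite-rank}, compose $T$ with an isomorphism of its range into $L_p$. In \eqref{sums}, choose operators $V_m$ for the $m$th coordinates of the given vectors, and take their direct sum.\end{proof}

The next proposition produces the ideals. Separating ideals by a bounded sequence of functionals goes back to \cite{SZ18}, and the passage from subsets of $\N$ to $2^{\cc}$ ideals is a variant of an observation in \cite{JS21}; see also \cite[\S2]{FSZ21}.

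\begin{proposition}\label{criterion}Let $Z$ be a Banach space, let $(T_A)_{A\subseteq\N}$ be operators on $Z$, and let $(\phi_m)$ be a bounded sequence in $\cL(Z)^*$. Suppose there are $\delta_m>0$ and $M_m\in\N$ such that
\begin{itemize}
\item[(i)] $\phi_m(T_A)=1$ whenever $m\in A$;
\item[(ii)] $|\phi_m(S)|\leq\delta_m\lambda_{M_m}(S)$ for all $S\in\cL(Z)$;
\item[(iii)] $\sup_{A\not\ni m}\delta_m\lambda_{M_m}(T_A)\to0$ as $m\to\infty$.
\end{itemize}
Then $\cL(Z)$ has $2^{\cc}$ pairwise incomparable closed ideals. If $Z=Y^*$ and every $T_A$ is an adjoint operator, then so does $\cL(Y)$.\end{proposition}

\begin{proof}For a free ultrafilter $\mathcal{U}$ on $\N$, put
\[\mathcal{J}_{\mathcal{U}}=\left\{S\in\cL(Z):\lim_{\mathcal{U}}\phi_m(RSR')=0\text{ for all }R,R'\in\cL(Z)\right\}.\]
This is an ideal, and it is closed because $(\phi_m)$ is bounded. If $A\in\mathcal{U}$ then $T_A\notin\mathcal{J}_{\mathcal{U}}$ by (i). If $A\notin\mathcal{U}$ then $T_A\in\mathcal{J}_{\mathcal{U}}$ by (ii), (iii) and Proposition \ref{properties}\eqref{ideal}. Distinct ultrafilters therefore give incomparable ideals, and there are $2^{\cc}$ free ultrafilters. For the last assertion use the closed ideals $\{S\in\cL(Y):S^*\in\mathcal{J}_{\mathcal{U}}\}$.\end{proof}

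Let us now describe the finite objects from which $T_A$ and $\phi_m$ will be assembled. A {\bf $\boldsymbol{p}$-system} for a dual pair $(E,F)$ consists of a finite probability space $\Omega$ and vectors
\[\xi_i,\eta_i\in L_p(\Omega;E),\qquad\xi_i^*,\eta_i^*\in L_{p'}(\Omega;F),\qquad i=1,\dots,m.\]
With such a system we always associate the maps
\[Qf=\big(\ip{f}{\eta_i^*}\big)_{i=1}^m,\qquad Ja=\sum_{i=1}^ma_i\xi_i,\qquad T=JQ,\qquad\phi(S)=\frac1m\sum_{i=1}^m\ip{S\eta_i}{\xi_i^*}.\]
Thus $T$ is a finite-rank operator on $L_p(\Omega;E)$, and $\phi$ is a functional on $\cL(L_p(\Omega;E))$.

\begin{definition}\label{rich}A dual pair is {\bf $\boldsymbol{p}$-rich} if there is a constant $C\geq1$ with the following property. For all $N\in\N$ and $\delta>0$ there are a $p$-system and an integer $M$ such that
\[\phi(T)=1,\qquad\norm{\phi}\leq C,\qquad\lambda_{p,N}(T)\leq C,\]
and $|\phi(S)|\leq\delta\lambda_{p,M}(S)$ for all $S\in\cL(L_p(\Omega;E))$.\end{definition}

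Recall that if $Y$ is isomorphic to a complemented subspace of $Z$, then $\cL(Z)$ has at least as many closed ideals as $\cL(Y)$ (see the end of \cite[\S3]{SW16}). We can now prove the main result of this section.

\begin{theorem}\label{reduction}Let $X$ be a Banach space and $1<p<\infty$. Suppose that $(X,X^*)$ is $p$-rich or $(X^*,X)$ is $p'$-rich. Then $\cL(\ell_p(X))$ has at least $2^{\cc}$ closed ideals. If $X$ has a basis and $X_n$ is the span of its first $n$ vectors, the same holds for $\cL\big((\bigoplus X_n)_{\ell_p}\big)$.\end{theorem}

\begin{proof}Let $(E,F)$ be the rich pair and $s\in\{p,p'\}$ its exponent, and write $\lambda_N=\lambda_{s,N}$. We choose $\Omega_m$, $T_m$, $\phi_m$ and $M_m$ inductively. At step $m$ put
\[D_m=C+\sum_{k<m}\sup_N\lambda_N(T_k),\]
which is finite by Proposition \ref{properties}\eqref{finite-rank}. Then apply Definition \ref{rich} with $N=1+\sum_{k<m}M_k$ and $\delta=\delta_m:=1/(mD_m)$.

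The space $Z=(\bigoplus L_s(\Omega_m;E))_{\ell_s}$ is isometric to $\ell_s(E)$. Let $T_A$ act as $T_m$ on the $m$th summand for $m\in A$, and as $0$ on the others. Extend $\phi_m$ to $\cL(Z)$ by compressing to the $m$th summand. Conditions (i) and (ii) of Proposition \ref{criterion} are clear. For $k\neq m$ we have $\lambda_{M_m}(T_k)\leq D_m$, so (iii) follows from Proposition \ref{properties}\eqref{sums}. If $(E,F)=(X^*,X)$, then $Z$ is the dual of $(\bigoplus L_p(\Omega_m;X))_{\ell_p}\cong\ell_p(X)$, and each $T_A$ is an adjoint because the vectors $\eta_i^*$ take values in $X$. This proves the first assertion in both cases.

Suppose now that $X$ has a basis. Let $P_n$ denote the basis projections, or their adjoints if $(E,F)=(X^*,X)$, acting pointwise on $E$-valued functions. For any system, $\phi(P_nTP_n)$ is a finite linear combination of products $\langle P_n\eta_i,\eta_j^*\rangle\langle P_n\xi_j,\xi_i^*\rangle$, so it tends to $\phi(T)$. After increasing $C$ and normalizing, we may therefore arrange at each step that $T_m=P_{n_m}T_mP_{n_m}$ for some $n_m$. The operators on $\ell_p(X)$ which separate our ideals then lie in $P\cL(\ell_p(X))P$, where $P$ is the bounded projection onto $Y=(\bigoplus L_p(\Omega_m;X_{n_m}))_{\ell_p}$. Intersecting the ideals with this subalgebra gives $2^{\cc}$ closed ideals of $\cL(Y)$. Finally, $Y$ is isomorphic to a complemented subspace of $(\bigoplus X_n)_{\ell_p}$.\end{proof}

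\section{Closed ideals in $\cL(\ell_p(X))$, $1<p<\infty$}

In 1978 Pietsch \cite[Chapter 5]{Pi78} asked whether $\cL(\ell_p\oplus\ell_q)$ and $\cL(L_1)$ have infinitely many closed ideals. The first question was answered in the reflexive range by Schlumprecht and Zs\'ak \cite{SZ18}, and Sirotkin and Wallis \cite{SW16} completed the answer by treating $\ell_1\oplus\ell_q$. The spaces $\ell_p\oplus c_0$ followed in \cite{FSZ17}. The second question was answered in \cite{JPS20}; see \cite{Na26} for recent progress on $L_1$. The exact count $2^{\cc}$ was obtained for $L_p$ in \cite{JS21} and for $\ell_p\oplus\ell_q$ in \cite{FSZ21}. The general criteria in those two papers assume an unconditional basis or decomposition, together with an operator having special properties.

Classical spaces with few closed ideals are rare. Besides $\ell_p$ and $c_0$, there are $(\bigoplus\ell_2^n)_{c_0}$ and $(\bigoplus\ell_2^n)_{\ell_1}$, which have exactly four (\cite{LLR04}, \cite{LSZ06}). In particular, the conjecture of the introduction is false at the endpoints. Finding further classical spaces whose closed ideals can be classified is posed as a challenge in \cite{BKL20}. The following theorems sharply restrict where such spaces can be found.

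\begin{theorem}\label{main}Let $X$ be a separable non-Hilbertian Banach space. Assume that $X$ has nontrivial type, or that one of $X$ and $X^*$ has no finite cotype. Let $1<p<\infty$. Then $\cL(\ell_p(X))$ has exactly $2^{\cc}$ closed ideals, except possibly when
\begin{itemize}
\item[(E1)] $p>2$, $X$ has type $2$, and $q_X=p$; or
\item[(E2)] $p<2$, $X$ has cotype $2$, and $p_X=p$.
\end{itemize}
In particular, there is at most one exceptional value of $p$, and it is not $2$.\end{theorem}

\begin{theorem}\label{hilbert}Let $X$ be a nonzero separable Banach space with the approximation property. Then $\cL(\ell_2(X))$ has exactly three closed ideals if $X$ is Hilbertian, and exactly $2^{\cc}$ otherwise.\end{theorem}

By Proposition \ref{facts}\eqref{lattice}, the assumption of Theorem \ref{main} holds for every Banach lattice. It excludes only the spaces of trivial type such that both $X$ and $X^*$ have finite cotype, for instance Pisier's spaces \cite[Chapter 10]{Ps86}, which fail the approximation property.

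Both theorems will be deduced from Theorem \ref{reduction}, so when $X$ has a basis they hold equally for $(\bigoplus X_n)_{\ell_p}$. Taking $X=\ell_q$ or $c_0$, and recalling that $(\bigoplus\ell_2^n)_{\ell_p}\cong\ell_p$, we obtain the count for all the reflexive Besov sequence spaces. For $q\in\{1,\infty\}$ these algebras were shown in \cite{KL16} to have a unique maximal ideal.

\begin{corollary}Let $1<p<\infty$ and $1\leq q\leq\infty$. Then $\cL\big((\bigoplus\ell_q^n)_{\ell_p}\big)$ has exactly three closed ideals if $q\in\{2,p\}$, and exactly $2^{\cc}$ otherwise.\end{corollary}

A general Banach space has no obvious supply of operators. We shall build them from two unrelated finite families which witness the failure of cotype $2$. One family gives the map $Q$, and random samples from the other give the map $J$. The resulting operator is a vector-valued relative of the operator on Rosenthal's space used in \cite{JS21}.

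Until the end of Proposition \ref{rich-type}, let $(E,F)$ be a dual pair of spaces with nontrivial type. Let $\tau(n)$ be the least constant such that
\[\Big\lVert\sum_{j=1}^nr_jy_j\Big\rVert_2\leq\tau(n)\Big(\sum_{j=1}^n\norm{y_j}^2\Big)^{1/2}\qquad\text{for all }y_1,\dots,y_n\in F.\]
The sequence $\tau$ is nondecreasing and submultiplicative, and $1\leq\tau(n)\leq\sqrt n$. Hence
\[\sigma:=\lim_{n\to\infty}\frac{\log\tau(n)}{\log n}=\inf_{n\geq2}\frac{\log\tau(n)}{\log n}\]
exists, and $n^\sigma\leq\tau(n)\lesssim n^\rho$ for every $\rho>\sigma$.

Write $\rho=\frac12-\frac1r$ with $2<r<\infty$. If $F$ has type $r'$ then $\tau(n)\lesssim n^\rho$. Conversely, if $\rho>\sigma$ then $F$ has type $r'$. Indeed, if $\sum\norm{y_j}^{r'}=1$ and the norms decrease, then the indices $2^k\leq j<2^{k+1}$ contribute at most $\tau(2^k)2^{-k\rho}$ to the Rademacher average, and these numbers are summable. By Proposition \ref{facts}\eqref{Kconvex} it follows that
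\begin{equation}\label{sigma}\sigma=\frac12-\frac1{q_E}<\frac12.\end{equation}

\begin{proposition}\label{witness}For every $n$ there are $x_1,\dots,x_n\in E$ and $y_1,\dots,y_n\in F$ such that
\[\norm{x_j}\lesssim\tau(n),\qquad\norm{y_j}\leq\frac1{\tau(n)},\qquad\Big\lVert\sum r_jx_j\Big\rVert_2\lesssim\sqrt n,\qquad\sum\ip{x_j}{y_j}=n.\]
\end{proposition}

\begin{proof}Put $\tau=\tau(n)$, and choose $v_1,\dots,v_n\in F$ with $\sum\norm{v_j}^2=n$ and $\norm{\sum r_jv_j}_2\geq\tau\sqrt n/2$. Replace each $v_j$ by $m_j=\lfloor\norm{v_j}^2\rfloor+1$ copies of $v_j/\sqrt{m_j}$. This gives at most $2n$ vectors of norm at most one. Their Rademacher sum has the form $\sum\zeta_jv_j$, where the $\zeta_j$ are independent and symmetric and $\E|\zeta_j|\geq1/2$. By Jensen's inequality its $L_2$-norm is at least $\tau\sqrt n/4$. Pad the family with zeros to length $2n$, keep the half with the larger Rademacher average, and divide by $\tau$. We obtain $y_1,\dots,y_n$ with $\norm{y_j}\leq1/\tau$ and $\norm{\sum r_jy_j}_2\geq\sqrt n/8$.

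Take $f\in L_2(\{-1,1\}^n;E)$ with $\norm{f}_2\leq17\sqrt n$ and $\ip{f}{\sum r_jy_j}=2n$, and set $x_j=\E(r_jf)$. Then $\sum\ip{x_j}{y_j}=2n$, and Proposition \ref{facts}\eqref{Kconvex} gives $\norm{\sum r_jx_j}_2\leq K\sqrt n$ with $K$ independent of $n$. Dualizing the definition of $\tau$ gives $\sum\norm{x_j}^2\leq\tau^2K^2n$. So if $B=\{j:\norm{x_j}>K^2\tau\}$, then
\[\sum_{j\in B}|\ip{x_j}{y_j}|\leq\sum_{j\in B}\frac{\norm{x_j}^2}{K^2\tau^2}\leq n.\]
Replace $x_j$ by $0$ for $j\in B$. The sum $\sum\ip{x_j}{y_j}$ is now at least $n$, and scaling the $x_j$ down makes it equal to $n$.\end{proof}

The next estimate says that a widely spread combination of random samples is controlled by the $\ell_2$-norm of its coefficients.

\begin{proposition}\label{sampling}Let $G$ be a Banach space, $q_G<r<\infty$ and $1\leq s<\infty$. Let $x_1,\dots,x_n\in G$ satisfy $\norm{\sum r_jx_j}_2\leq\sqrt n$. Let $\varepsilon_i$ be uniform on $\{-1,1\}$ and $j_i$ uniform on $\{1,\dots,n\}$, all independent. Then for every finite scalar sequence $a$,
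\[\Big\lVert\sum_ia_i\varepsilon_ix_{j_i}\Big\rVert_s\lesssim\norm{a}_2+n^{\frac12-\frac1r}\norm{a}_r+\norm{a}_\infty\max_j\norm{x_j}.\]
\end{proposition}

\begin{proof}The sum equals $\sum_jc_jx_j$, where $c_j=\sum_ia_i\varepsilon_i\mathbf{1}_{\{j_i=j\}}$. The law of $c=(c_j)$ is invariant under changes of signs of its coordinates. The operator $u:\ell_\infty^n\to L_2(G)$ given by $ub=\sum b_jr_jx_j$ has norm at most $\sqrt n$. By Proposition \ref{facts}\eqref{summing},
\[\Big\lVert\sum_jc_jx_j\Big\rVert_2=\big(\E\norm{uc}^2\big)^{1/2}\leq\big(\E\norm{uc}^r\big)^{1/r}\lesssim\sqrt n\,\max_j\norm{c_j}_r.\]
Proposition \ref{moments}\eqref{rosenthal} gives $\norm{c_j}_r\lesssim n^{-1/2}\norm{a}_2+n^{-1/r}\norm{a}_r$. Finally, pass from $L_2$ to $L_s$ by Proposition \ref{moments}\eqref{HJ}.\end{proof}

We now carry out the construction. It has two parameters, the sizes $n$ and $m$ of the two families.

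\begin{proposition}\label{estimates}Let $1<p<\infty$ and $\sigma<\rho<\frac12$, and put $\beta=\max\{0,\frac12-\frac1p\}$. For all $n\leq m$ there is a $p$-system with $\phi(T)=1$ and $\norm{\phi}\lesssim1$ such that, for all $N$ and $S$,
\begin{itemize}
\item[(a)] $\lambda_N(T)\lesssim1+Nn^\rho/\tau(m)$;
\item[(b)] $\lambda_N(T)\lesssim1+N\tau(n)^2/\tau(m)$, if $E$ has type $2$;
\item[(c)] $|\phi(S)|\lesssim m^\beta\,\tau(n)^{-1}\lambda_{3^m}(S)$;
\item[(d)] $|\phi(S)|\lesssim\tau(m)^{\rho/\beta}\,\tau(n)^{-1}\lambda_{3^m}(S)$, if $p>2$ and $\tau(m)\leq m^\beta$.
\end{itemize}
The implied constants depend only on $E$, $F$, $p$ and $\rho$.\end{proposition}

\begin{proof}Define $r$ by $\rho=\frac12-\frac1r$. Then $r>q_E$, and $F$ has type $r'$. Let $(x_j,y_j)_{j\leq n}$ and $(x_i',y_i')_{i\leq m}$ be given by Proposition \ref{witness}. Let $\Omega$ carry random variables $(\varepsilon_i,j_i)_{i\leq m}$ as in Proposition \ref{sampling}, and set
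\[\xi_i=\varepsilon_ix_{j_i},\qquad\xi_i^*=\varepsilon_iy_{j_i},\qquad\eta_i=\varepsilon_ix_i',\qquad\eta_i^*=\varepsilon_iy_i'.\]
Then $T\eta_i=\ip{x_i'}{y_i'}\xi_i$ and $\ip{\xi_i}{\xi_i^*}=1$, so $\phi(T)=1$.

For a real number $1\leq k\leq m$, let $\theta_1,\dots,\theta_m$ be independent symmetric $\{-1,0,1\}$-valued random variables, on another probability space, with $\E\theta_i^2=k/m$. Then
\begin{equation}\label{average}\phi(S)=\frac1k\,\E_\theta\ip{S\sum\theta_i\eta_i}{\sum\theta_i\xi_i^*}.\end{equation}
For every choice of signs we have $\norm{\sum\pm\eta_i}_p\lesssim\sqrt m$. Since $\norm{\sum r_jy_j}_2\leq\sqrt n$, we may also apply Proposition \ref{sampling} in $F$, with a fixed exponent $t>q_F$, and obtain
\[\norm{\sum\pm\xi_i^*}_{p'}\lesssim\sqrt m+n^{\frac12-\frac1t}m^{\frac1t}+1\lesssim\sqrt m.\]
So \eqref{average} with $k=m$ gives $\norm{\phi}\lesssim1$.

Next we estimate $Q$ and $J$. The definition of $\tau$ and the type $r'$ of $F$ bound $\norm{\sum b_i\eta_i^*}_{p'}$ from above. By duality these bounds read
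\begin{equation}\label{Q}\norm{Qf}_2\lesssim\norm{f},\qquad\norm{Qf}_r\lesssim\frac{\norm{f}}{\tau(m)},\qquad\norm{(Qf)|_B}_2\lesssim\frac{\tau(n)}{\tau(m)}\norm{f}\quad(\#B\leq n).\end{equation}
Since $\norm{x_j}\lesssim\tau(n)\lesssim n^\rho$, Proposition \ref{sampling} gives
\begin{equation}\label{J}\norm{Ja}\lesssim\norm{a}_2+n^\rho\norm{a}_r.\end{equation}
Hence $\norm{Tf}\lesssim\norm{Qf}_2+n^\rho\tau(m)^{-1}\norm{f}$, and (a) follows from Proposition \ref{properties}\eqref{dominated}.

For (b), write $a=a'+a''$, where $a'$ is the restriction of $a$ to its $n$ coordinates of largest modulus. Then $\norm{a''}_\infty\leq n^{-1/2}\norm{a}_2$, so $\norm{a''}_r\leq n^{-\rho}\norm{a}_2$, and \eqref{J} gives $\norm{Ja''}\lesssim\norm{a}_2$. Conditioning on $(j_i)$ and using type $2$, we get $\norm{Ja'}\lesssim\tau(n)\norm{a'}_2$. With $a=Qf$, the last estimate in \eqref{Q} yields $\norm{Tf}\lesssim\norm{Qf}_2+\tau(n)^2\tau(m)^{-1}\norm{f}$, which proves (b).

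For (c) and (d) we may assume $\lambda_{3^m}(S)<1$. Choose an operator $V$ into $L_p$ with $\norm{V}\leq1$ and $\norm{Sf}\leq\norm{Vf}$ for the $3^m$ vectors $f=\sum\theta_i\eta_i$, $\theta_i\in\{-1,0,1\}$. The functions $f_i=V\eta_i$ satisfy $\norm{f_i}\lesssim\tau(m)$ and $\norm{\sum\pm f_i}\lesssim\sqrt m$. As $L_p$ has cotype $\max\{2,p\}$,
\[|\phi(S)|\leq\frac1{\tau(n)}\cdot\frac1m\sum\norm{f_i}\lesssim\frac{m^\beta}{\tau(n)},\]
which is (c).

Now let $p>2$. Khintchine's inequality gives $\norm{(\sum f_i^2)^{1/2}}_p\lesssim\sqrt m$. Apply Proposition \ref{moments}\eqref{rosenthal} to $\sum\theta_if_i$ at each point of $[0,1]$ and integrate. We get
\begin{align*}\Big(\E_\theta\Big\lVert\sum\theta_if_i\Big\rVert_p^p\Big)^{1/p}&\lesssim\Big(\frac km\Big)^{1/2}\Big\lVert\Big(\sum f_i^2\Big)^{1/2}\Big\rVert_p+\Big(\frac km\sum\norm{f_i}_p^p\Big)^{1/p}\\&\lesssim k^{1/2}+k^{1/p}\tau(m).\end{align*}
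On the other side, let $\nu=\sum|\theta_i|$, so that $\E\nu^2\leq2k^2$. The type of $F$ gives $\norm{\sum\theta_i\xi_i^*}_{p'}\lesssim\nu^{1/r'}/\tau(n)$. By \eqref{average} and the Cauchy--Schwarz inequality,
\[|\phi(S)|\lesssim\frac{k^{1/r'}\big(k^{1/2}+k^{1/p}\tau(m)\big)}{k\,\tau(n)}=\frac{k^\rho\big(1+k^{-\beta}\tau(m)\big)}{\tau(n)}.\]
Under the hypothesis of (d) the number $k=\tau(m)^{1/\beta}$ lies in $[1,m]$, and this choice proves (d).\end{proof}

Estimates (a) and (b) ask for $m$ to be large compared with $n$. When $p>2$, estimates (c) and (d) ask for it not to be too large. The two demands can be reconciled provided $\sigma\neq\beta$.

\begin{proposition}\label{rich-type}Suppose that $F$ does not have type $2$. Then $(E,F)$ is $p$-rich for every $1<p\leq2$. If $E$ has type $2$, then it is also $p$-rich for every $2<p<\infty$ with $p\neq q_E$.\end{proposition}

\begin{proof}By assumption $\tau(n)\to\infty$. In each case below $\rho$ is chosen independently of $N$ and $\delta$, so the constants in Proposition \ref{estimates} are uniform.

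If $p\leq2$ then $\beta=0$. Fix any admissible $\rho$. First take $n$ so large that (c) gives $|\phi(S)|\leq\delta\lambda_{3^m}(S)$ for all $m\geq n$. Then take $m\geq n$ with $\tau(m)\geq Nn^\rho$, and use (a).

Let $p>2$. By \eqref{sigma} we have $\sigma\neq\beta$. It suffices to choose $m=m(n)\geq n$ so that, as $n\to\infty$, the coefficient of $N$ in (a) or (b) tends to zero, as does the coefficient of $\lambda_{3^m}(S)$ in (c) or (d).

Suppose first that $\sigma>0$. Choose $\kappa>1$ such that $\kappa\beta<\sigma$ if $\beta<\sigma$, and $\kappa^3\sigma<\beta$ if $\sigma<\beta$. Take $\sigma<\rho<\min\{\kappa\sigma,\frac12\}$ and $m=\lceil n^\kappa\rceil$. In (a) we have
\[n^\rho/\tau(m)\leq n^{\rho-\kappa\sigma}\to0.\]
If $\beta<\sigma$ we use (c), since $m^\beta/\tau(n)\lesssim n^{\kappa\beta-\sigma}\to0$. If $\sigma<\beta$, then $\tau(m)\leq m^\beta$ for large $m$, and we use (d). Indeed,
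\[\tau(m)^{\rho/\beta}/\tau(n)\lesssim n^{\kappa\rho^2/\beta-\sigma}\to0,\]
because $\kappa\rho^2/\beta<\kappa^3\sigma^2/\beta<\sigma$.

Suppose finally that $\sigma=0$. Take $\rho=\beta/4$, and let $m$ be the least integer with $\tau(m)\geq\tau(n)^3$. For large $n$ we have $m>n$ and $\tau(m)\leq m^\beta$, and also
\[\tau(m)\leq\tau(2)\tau(m-1)\leq\sqrt2\,\tau(n)^3.\]
The coefficient in (b) is at most $\tau(n)^{-1}$, and the one in (d) is $\lesssim\tau(n)^{-1/4}$.\end{proof}

Without nontrivial type, Proposition \ref{witness} is not available, and we use a second construction. Here $Q$ may have large norm, but its restriction to any small set of coordinates is uniformly bounded. This is the role played by restricted isometries in \cite{FSZ17}. We obtain the property by supporting the functionals on independent events of small probability.

\begin{proposition}\label{thinning}Let $(E,F)$ be a dual pair, $1<p<\infty$ and $0<t\leq1$. Let $\theta_1,\dots,\theta_m$ be independent symmetric $\{-1,0,1\}$-valued random variables on $\Omega$ with $\E|\theta_i|=t$. Suppose that $\norm{\eta_i^*(\omega)}\leq2t^{-1/p'}|\theta_i(\omega)|$ for all $i$ and $\omega$. Then $\norm{(Qf)|_B}_p\lesssim\norm{f}$ whenever $\#B\leq1/t$.\end{proposition}

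\begin{proof}Let $\nu=\sum_{i\in B}|\theta_i|$. By H\"older's inequality and independence,
\[\E\Big(\sum_{i\in B}|b_i\theta_i|\Big)^{p'}\leq\sum_{i\in B}|b_i|^{p'}\E\big(|\theta_i|\nu^{p'-1}\big)\leq t\norm{b}_{p'}^{p'}\,\E(1+\nu)^{p'-1}.\]
The last expectation is bounded in terms of $p$, since $\E e^\nu\leq e^{e-1}$. Therefore $\norm{\sum_{i\in B}b_i\eta_i^*}_{p'}\lesssim\norm{b}_{p'}$, and the result follows by duality.\end{proof}

\begin{proposition}\label{rich-infinity}Let $(E,F)$ be a dual pair such that $E$ has no finite cotype. Then $(E,F)$ is $p$-rich for every $1<p<\infty$.\end{proposition}

\begin{proof}Fix $N$, and let $\theta_1,\dots,\theta_m$ be as in Proposition \ref{thinning} with $t=1/N$. By Proposition \ref{facts}\eqref{MP} there are $x_1,\dots,x_m\in E$ with $\norm{a}_\infty\leq\norm{\sum a_ix_i}\leq2\norm{a}_\infty$ for all $a$. Choose $y_i\in F$ with $\norm{y_i}\leq2$ and $\ip{x_i}{y_i}=1$, and set
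\[\xi_i=x_i,\qquad\xi_i^*=y_i,\qquad\eta_i=t^{-1/p}\theta_ix_i,\qquad\eta_i^*=t^{-1/p'}\theta_iy_i.\]
Then $T\eta_i=\xi_i$, $\phi(T)=1$ and $\norm{\phi}\leq4$.

Given $f_1,\dots,f_N$, choose for each $k$ a coordinate at which $|Qf_k|$ is maximal, and let $B$ be the set of these coordinates. Then $\norm{Tf_k}\leq2\norm{(Qf_k)|_B}_p$. So $\lambda_N(T)\lesssim1$ by Propositions \ref{thinning} and \ref{properties}\eqref{dominated}.

Finally, $\norm{\sum\pm\eta_i}_p\leq2N^{1/p}$, and the cotype of $L_p$ gives
\[|\phi(S)|\leq\frac2m\sum\norm{S\eta_i}\lesssim m^{-1/\max\{2,p\}}N^{1/p}\lambda_m(S).\]
It remains to take $m$ large.\end{proof}

\begin{proposition}\label{rich-two}Let $(E,F)$ be a dual pair such that $E$ does not have cotype $2$. Then $(E,F)$ is $2$-rich.\end{proposition}

\begin{proof}For a symmetric, finitely valued random vector $\zeta$ in $E$, let $\gamma(\zeta)$ be the $L_2$-norm of the centered Gaussian vector with the same covariance. If the $\zeta_i$ are independent copies of $\zeta$, then
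\begin{equation}\label{CLT}\Big\lVert\sum a_i\zeta_i\Big\rVert_2\to\gamma(\zeta)\qquad\text{as }\norm{a}_\infty\to0\text{ with }\norm{a}_2=1.\end{equation}
This follows from the finite-dimensional central limit theorem, because the fourth moments stay bounded.

For every $\epsilon>0$ there is such a $\zeta$ with values in the unit sphere and $\gamma(\zeta)<\epsilon$. Indeed, by Proposition \ref{facts}\eqref{MP} there are nonzero $x_j\in E$ with $\sum\norm{x_j}^2=1$ and $\norm{\sum g_jx_j}_2<\epsilon$, where the $g_j$ are independent standard Gaussians. Choose $j$ with probability $\norm{x_j}^2$, and let $\zeta$ be $x_j/\norm{x_j}$ with a random sign.

Now fix $N$ and $\delta$. Choose $\zeta$ as above with $\gamma(\zeta)<\delta/2$. Let $\zeta^*$ be an $F$-valued function of $\zeta$ such that $\norm{\zeta^*}\leq2$ and $\ip{\zeta}{\zeta^*}=1$ pointwise. Let $D$ be twice the type $2$ constant of the finite-dimensional space spanned by the values of $\zeta^*$.

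Next choose $\zeta'$ as above with $\gamma(\zeta')<1/(ND)$, and put
\[u=\sup\Big\{\Big\lVert\sum c_l\zeta_l'\Big\rVert_2:c\in c_{00},\ \norm{c}_2=1\Big\},\]
where the $\zeta_l'$ are independent copies of $\zeta'$. Then $1\leq u<\infty$. Pick a unit vector $c$ with $v:=\norm{\sum c_l\zeta_l'}_2\geq\max\{1,u/2\}$, and let $\xi=v^{-1}\sum c_l\zeta_l'$. Then $\norm{\xi}_2=1$ and $\gamma(\xi)<1/(ND)$, and independent copies of $\xi$ satisfy $\norm{\sum a_i\xi_i}_2\leq2\norm{a}_2$.

By \eqref{CLT} there is $n$ such that $\norm{\sum a_i\xi_i}_2\leq1/(ND)$ whenever $\norm{a}_2=1$ and $\norm{a}_\infty\leq n^{-1/2}$. The same holds when $\norm{a}_2\leq1$, since adding independent symmetric terms does not decrease the $L_2$-norm. Hence, if $B(a)$ is a set of $n$ coordinates of $a$ of largest modulus,
\begin{equation}\label{head}\Big\lVert\sum a_i\xi_i\Big\rVert_2\leq2\norm{a|_{B(a)}}_2+\frac{\norm{a}_2}{ND}.\end{equation}

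Let $t=1/(nN)$ and $m\geq n$. On a finite probability space take, for $i\leq m$, copies $\xi_i$ of $\xi$, copies $(\zeta_i,\zeta_i^*)$ of $(\zeta,\zeta^*)$, and variables $\theta_i$ as in Proposition \ref{thinning}, all independent. Set
\[\eta_i=t^{-1/2}\theta_i\zeta_i,\qquad\eta_i^*=t^{-1/2}\theta_i\zeta_i^*,\]
and choose $\xi_i^*$ with $\norm{\xi_i^*}_2\leq2$ and $\ip{\xi_i}{\xi_i^*}=1$. Then $T\eta_i=\xi_i$, $\phi(T)=1$ and $\norm{\phi}\leq2$.

By the choice of $D$ we have $\norm{\sum b_i\eta_i^*}_2\leq D\norm{b}_2$, and so $\norm{Qf}_2\leq D\norm{f}$. Given $f_1,\dots,f_N$, let $B=\bigcup_kB(Qf_k)$. Then $\#B\leq1/t$, and \eqref{head} gives
\[\norm{Tf_k}\leq2\norm{(Qf_k)|_B}_2+\frac1N\norm{f_k}.\]
So $\lambda_N(T)\lesssim1$ by Propositions \ref{thinning} and \ref{properties}\eqref{dominated}.

Finally, the $\eta_i$ are independent, symmetric and identically distributed, with the same covariance as $\zeta$. By \eqref{CLT} we may take $m$ so large that $\norm{\sum\pm\eta_i}_2\leq\delta\sqrt m/2$. For any operator $V$ into $L_2$, the parallelogram law then gives $\frac1m\sum\norm{V\eta_i}\leq\frac\delta2\norm{V}$. Therefore $|\phi(S)|\leq\delta\lambda_m(S)$.\end{proof}

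\begin{proof}[Proof of Theorem \ref{main}]By separability there are at most $2^{\cc}$ closed ideals, so it suffices to verify the hypothesis of Theorem \ref{reduction}. If $X$ or $X^*$ has no finite cotype, apply Proposition \ref{rich-infinity}.

Suppose that $X$ has nontrivial type. If $p\geq2$ let $(E,F)=(X,X^*)$ and $s=p$. If $p<2$ let $(E,F)=(X^*,X)$ and $s=p'$. We must show that $(E,F)$ is $s$-rich or $(F,E)$ is $s'$-rich. If $E$ does not have type $2$, then $(F,E)$ is $s'$-rich by Proposition \ref{rich-type}, as $s'\leq2$. If $E$ has type $2$ then $F$ does not, by Proposition \ref{facts}\eqref{Kconvex},\eqref{kwapien}. In that case Proposition \ref{rich-type} shows that $(E,F)$ is $s$-rich unless $s>2$ and $q_E=s$. This last possibility is (E1) when $p>2$, and by Proposition \ref{facts}\eqref{Kconvex} it is (E2) when $p<2$.\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]If $X$ is Hilbertian then $\ell_2(X)\cong\ell_2$, and Calkin's theorem applies. Otherwise one of $X$ and $X^*$ fails to have cotype $2$, by Proposition \ref{facts}\eqref{pisier}. Now apply Proposition \ref{rich-two} and Theorem \ref{reduction}.\end{proof}

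\section{Closed ideals in $\cL(X)$, $X$ rearrangement invariant}

In a rearrangement invariant function space, independence can take the place of the $\ell_p$-sum. For $X=L_p$ the next theorem is the main result of \cite{JS21}, whose proof also works with spans of independent random variables. Our statement allows $X$ to be arbitrarily close to $L_2$. It covers, for example, all the Lorentz spaces $L_{p,q}$ with $1<p<\infty$, $1\leq q<\infty$ and $(p,q)\neq(2,2)$, and the Zygmund spaces $L_2(\log L)^\alpha$ with $\alpha\neq0$.

\begin{theorem}Let $X\neq L_2$ be a separable rearrangement invariant space on $[0,1]$. Suppose that $L_r\subseteq X\subseteq L_2$ or $L_2\subseteq X\subseteq L_{r'}$ for some $2<r<\infty$. Then $\cL(X)$ has exactly $2^{\cc}$ closed ideals.\end{theorem}

\begin{proof}Identify $X^*$ with the K\"othe dual of $X$. Let $(E,F)=(X,X^*)$ in the first case and $(E,F)=(X^*,X)$ in the second. We have continuous inclusions $L_r\subseteq E\subseteq L_2\subseteq F$. The simple functions are dense in $X$ and form a norming subspace of $X^*$. Since $X\neq L_2$, the norms of $F$ and $L_2$ are therefore not equivalent on simple functions. So there are symmetrically distributed simple functions with $L_2$-norm one and arbitrarily small $F$-norm.

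We choose such functions $\xi_m$ and $\eta_m$, and integers $n_m$, inductively. At step $m$ put $D_m=1+\sum_{k<m}n_k\norm{\xi_k}_E$, and arrange in turn that
\[\norm{\xi_m}_F\leq\frac1{mD_m},\qquad\epsilon_m:=\norm{\eta_m}_F\norm{\xi_m}_\infty\leq\frac1{m+\sum_{k<m}n_k},\qquad n_m\geq\norm{\eta_m}_\infty^2.\]
For $i\leq n_m$ let $\xi_{m,i}$ and $\eta_{m,i}$ be copies of $\xi_m$ and $\eta_m$ on $[0,1]$, the whole family being independent. For $A\subseteq\N$ and $f\in E$ define
\[T_Af=\sum_{m\in A}\sum_{i\leq n_m}\ip{f}{\eta_{m,i}}\xi_{m,i}.\]
The series converges in $L_2$, and $\norm{T_Af}_2\leq\norm{f}_2$. For finite $A$, Proposition \ref{moments}\eqref{HJ} gives
\begin{equation}\label{ri}\norm{T_Af}_E\lesssim\norm{T_Af}_r\lesssim\norm{T_Af}_2+\sup_{m\in A}\epsilon_m\norm{f}_E.\end{equation}
Since $\epsilon_m\to0$, the series converges in $E$ for every $A$, and \eqref{ri} persists. In the second case $T_A$ is an adjoint operator. Indeed, its transpose on $L_2$ is bounded for the norm of $X$ by duality, and $L_2$ is dense in $X$.

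Put $\phi_m(S)=n_m^{-1}\sum_i\ip{S\eta_{m,i}}{\xi_{m,i}}$, so that $\phi_m(T_A)=1$ for $m\in A$. For all signs, $\norm{\sum_i\pm\xi_{m,i}}_F\lesssim\sqrt{n_m}$ because $L_2\subseteq F$. Also $\norm{\sum_i\pm\eta_{m,i}}_E\lesssim\sqrt{n_m}$, by Proposition \ref{moments}\eqref{HJ} and the choice of $n_m$. Averaging over signs as in \eqref{average} gives $\norm{\phi_m}\lesssim1$, and the parallelogram law gives
\[|\phi_m(S)|\leq\norm{\xi_m}_F\cdot\frac1{n_m}\sum_i\norm{S\eta_{m,i}}_E\lesssim\frac{\lambda_{2,n_m}(S)}{mD_m}.\]

Finally let $m\notin A$. Estimate the terms of $T_A$ with index less than $m$ by the triangle inequality, and the others by \eqref{ri}. This gives
\[\norm{T_Af}_E\lesssim D_m\norm{f}_2+n_m^{-1}\norm{f}_E,\]
so $\lambda_{2,n_m}(T_A)\lesssim D_m$ by Proposition \ref{properties}\eqref{dominated}. The theorem now follows from Proposition \ref{criterion}, applied with $Z=E$ and $p=2$.\end{proof}

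\end{document}
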